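\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\Re}{\mathrm{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Smooth flexibility of closed surfaces in codimension two]
{Isometric embeddings of closed surfaces are smoothly flexible in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every strictly short embedding of a closed orientable Riemannian surface into $\R^4$ is a uniform limit of $\C^\infty$ isometric embeddings. The same holds for a strictly short immersion or embedding of any closed surface, provided that its normal Euler number vanishes or the Gauss curvature is negative somewhere. Hence every closed Riemannian surface embeds smoothly and isometrically in $\R^4$, except possibly a projective plane of nonnegative curvature. Projective planes of positive curvature are true exceptions.
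\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to show that, for closed surfaces in $\R^4$, the Nash-Kuiper theorem holds with $\C^\infty$ in place of $\C^1$. Let $(M,g)$ be a closed connected surface with a smooth Riemannian metric, and let $\kappa$ be its Gauss curvature. We consider the isometric immersion system:
\begin{equation}\label{II}
\langle du,du\rangle=g \qquad \mbox{for }\; u:M\to\R^4.
\end{equation}
A map $u$ is {\em strictly short} if its defect $\D(u)\doteq g-\langle du,du\rangle$ is positive definite. By Nash and Kuiper \cite{Nash1,Kuiper}, strictly short immersions and embeddings are uniform limits of $\C^1$ solutions, already in $\R^3$. In $\R^3$ this fails for $\C^2$ solutions. A basic question is how much regularity can be gained from additional codimensions.

The small slope limit of (\ref{II}) is the von K\'arm\'an system:
\begin{equation}\label{VK}
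\frac12(\nabla v)^T\nabla v+\mathrm{sym}\,\nabla w=A\qquad\mbox{for }\; v,w:\omega\subset\R^2\to\R^2,
\end{equation}
which is the weak form of the Monge-Amp\`ere system in dimension and codimension two. Inauen and Lewicka \cite{IL} showed that subsolutions of (\ref{VK}) are limits of $\C^{1,\alpha}$ solutions for every $\alpha<1$. They expected a parallel statement for isometric embeddings, as a flexible version of Poznyak's local existence theorem \cite{Poz}. Here we prove such a statement globally, and with no bound on the regularity.

\subsection{The main results}
A topological invariant, invisible below the regularity $\C^2$, now enters. The {\em normal Euler number} $e(u)$ of an immersion $u:M\to\R^4$ is the sum of the indices of a generic normal vector field. Each index is computed with local orientations of the tangent and normal planes that together give the orientation of $\R^4$. Thus $e(u)$ is defined also for nonorientable $M$. It is an even integer, invariant under regular homotopy, and it vanishes for embeddings of orientable surfaces \cite{W1,W2}.

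\begin{theorem}\label{th_final}
Let $u\in\C^1(M,\R^4)$ be a strictly short immersion. Assume that:
\begin{equation}\label{hyp}
e(u)=0\qquad\mbox{or}\qquad \min_M\kappa<0.
\end{equation}
Then for every $\eta>0$ there exists $\tilde u\in\C^\infty(M,\R^4)$, regularly homotopic to $u$, such that:
$$\|\tilde u-u\|_0\le\eta,\qquad \langle d\tilde u,d\tilde u\rangle=g\quad\mbox{on } M.$$
If $u$ is an embedding, then $\tilde u$ is an embedding isotopic to $u$.

Conversely, if $\kappa>0$ on $M$, then every $\C^2$ solution of (\ref{II}) has normal Euler number zero.
\end{theorem}

\noindent The converse is an elementary and classical observation, and it shows that some condition like (\ref{hyp}) is needed. Condition (\ref{hyp}) is automatic for embeddings of orientable surfaces, and for all immersions of surfaces with $\chi(M)<0$. We obtain:

\begin{corollary}\label{cor_emb}
Every closed connected Riemannian surface, other than a projective plane with $\kappa\ge0$, has a $\C^\infty$ isometric embedding into any given ball of $\R^4$. A projective plane with $\kappa>0$ has no $\C^2$ isometric embedding into $\R^4$.
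\end{corollary}

\noindent For example, every closed hyperbolic surface embeds smoothly and isometrically in $\R^4$, and it does so in every isotopy class of embeddings. If the regular homotopy class is not prescribed, then there are no exceptions:

\begin{corollary}\label{cor_map}
Every strictly short $\C^1$ map from a closed Riemannian surface to $\R^4$ is a uniform limit of $\C^\infty$ isometric immersions.
\end{corollary}

\noindent The dimension four cannot be lowered, since a closed $\C^2$ surface in $\R^3$ has a point of positive curvature. Theorem \ref{th_final} leaves one case undecided, namely $e(u)\neq0$ together with $\min\kappa=0$. We make no claim about that case.

\subsection{Comparison with the literature}
Nash \cite{Nash2} embedded closed surfaces smoothly and isometrically in $\R^{17}$, and Gromov \cite[\S3.2.4]{PDR} lowered the dimension to five. See \cite{GR,G17} for the history, including the question of dimension four and the obstruction for the projective plane. Poznyak \cite{Poz} solved (\ref{II}) on compact pieces of simply connected planar domains. Recently, it was proved in \cite{OAI} that every closed surface has a smooth isometric {\em immersion} in $\R^4$, and in \cite{OAI2} that smooth immersions in $\R^3$ may fail to exist even locally. The construction in \cite{OAI} starts from an immersion into a small round three-sphere. Its main theorem allows self-intersections and does not approximate a given short map.

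On the side of flexibility, the result of \cite{IL} was transferred to (\ref{II}) by Lewicka \cite{Lew}, for discs and with regularity $\C^{1,\alpha}$, $\alpha<1$. It was extended to higher dimensions in \cite{CHIL} and to Riemannian targets in \cite{IL2}. These works also cover metrics of low regularity, which we do not consider. Their schemes descend from \cite{CDS}, and they do not control second derivatives in the limit. To our knowledge, neither the smooth embeddability of closed surfaces in $\R^4$, nor the density of smooth solutions of (\ref{II}) on closed surfaces, was known before.

\subsection{Overview of the main estimates}
The analytic part of the proof is a perturbation theorem. It removes a positive defect that is small compared to the second fundamental form $\II_u$. Smallness is measured in charts, whose sizes and shapes may vary arbitrarily over $M$ as long as neighbouring charts are comparable. In a chart, $\II_u$ is the normal projection of $\nabla^2u$.

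\begin{theorem}\label{th_pert}
There is an integer $R$ such that for every $C_0\ge1$ there exists $\bar\delta>0$ with the following property. Let $(M,g)$ be a closed surface, $u\in\C^\infty(M,\R^4)$ and $0<\delta\le\bar\delta$. Assume that for each $x\in M$ we are given a weight $w_x>0$ and a smooth chart $y_x$ from a neighbourhood $U_x$ of $x$ onto the disc $B_4\subset\R^2$, with $y_x(x)=0$, such that:
\begin{itemize}
\item[(H1)] if $U_x\cap U_{x'}\neq\emptyset$, then $w_x\le C_0w_{x'}$, and the derivatives of $y_x\circ y_{x'}^{-1}$ of orders $1,\ldots,R$ are bounded by $C_0$;
\item[(H2)] in the chart $y_x$, for all $\xi\in\R^2$ and $j=2,\ldots,R$:
$$|(\nabla u)\xi|\ge \frac{w_x}{C_0}|\xi|,\qquad |\II_u|\ge\frac{w_x}{C_0},\qquad |\nabla^{j}u|\le C_0w_x;$$
\item[(H3)] in the chart $y_x$, for all $j=0,\ldots,R$:
$$\D(u)\ge\frac{\delta w_x^2}{C_0}\Id_2,\qquad |\nabla^j\D(u)|\le C_0\delta w_x^2.$$
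\end{itemize}
Then there exists a $\C^\infty$ solution $\tilde u$ of (\ref{II}) such that, for every $x$ and in the chart $y_x$:
\begin{equation}\label{close}
|\nabla^j(\tilde u-u)(x)|\le\delta^{1/4}w_x\qquad\mbox{for }\; j=0,1,2.
\end{equation}
\end{theorem}

\noindent No upper bound on $\nabla u$ is assumed. This makes the theorem uniform in the small slope limit (\ref{VK}), and it allows charts that are extremely thin in one direction.

An exact correction theorem under the hypothesis $\II_u\neq0$ is proved in \cite{OAI}. Theorem \ref{th_pert} is a scale invariant and anisotropic version of it. Our proof follows the same plan: oscillatory modes solved to high order, phases with widely separated weights, and accuracy that increases along the iteration. The two finite expansions involved are relatives of the integration by parts of \cite{CHI,IL} and of K\"all\'en's iteration \cite{Kallen}. We give a complete proof, since the uniformity is essential here.

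\subsection{Overview of the strategy of proofs}
The global construction differs from that in \cite{OAI}, where many primitive metrics are added one after another. After Nash's $\C^1$ approximation, we use only {\em one} large oscillation, and its phase is a Morse function $\varphi$. Write the defect as a sum of two primitive metrics, of sizes $a^2$ and $b^2$, the first one proportional to $d\varphi^2$. The oscillation removes almost all of the first. Its profile is a figure-eight corrugation in the style of Thurston \cite{Levy}, chosen so that the second fundamental form never vanishes.

The second primitive metric is not added by hand. The corrugated surface is unbalanced, in the sense exploited in \cite{IL}: it varies rapidly across the level curves of $\varphi$ and slowly along them. We may therefore use charts that are much shorter along the level curves than across them. In such charts the remaining defect is small, and Theorem \ref{th_pert} removes it.

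Near the critical points of $\varphi$ there is no oscillation. There we first install exact local solutions with no asymptotic directions. At a point of negative curvature, such a solution can be modelled on a holomorphic curve, which contributes $\pm2$ to the normal Euler number. This explains (\ref{hyp}). All our perturbations have small slope, so embeddings remain embeddings.

\subsection{Organization of the paper and notation}
Section \ref{sec_prep} collects the preparatory lemmas. Section \ref{sec_stage} contains the stage construction, which is iterated in section \ref{sec_iter} to prove Theorem \ref{th_pert}. In section \ref{sec_crit} we prepare the short immersion near the critical points. Section \ref{sec_final} introduces the corrugation and proves Theorem \ref{th_final} and its corollaries.

By $\langle du,dv\rangle$ we denote the symmetric tensor with entries $\frac12(\langle\partial_iu,\partial_jv\rangle+\langle\partial_ju,\partial_iv\rangle)$. Products of complex vectors are bilinear. The $\C^j$ norm is the largest of the suprema of the derivatives of orders at most $j$. We say that $v$ is {\em equivalent} to an immersion $u$ if it is joined to $u$ by a path of immersions, which are embeddings in case $u$ is one.

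\section{Five preparatory statements}\label{sec_prep}

We start with the standard mollification estimates, which follow from Taylor's formula.

\begin{lemma}\label{lem_moll}
Let $\phi\in\C_c^\infty(B_1)$ have integral $1$ and vanishing moments of orders $1,\ldots,q$. For $\tau\ge1$ put $S_\tau f=f*(\tau^2\phi(\tau\,\cdot))$. Then, for $0\le i\le j$ and $0\le s\le q$:
$$\|\nabla^jS_\tau f\|_{\C^0(B_1)}\le C\tau^{j-i}\|\nabla^if\|_{\C^0(B_2)},\qquad
\|f-S_\tau f\|_{\C^0(B_1)}\le C\tau^{-s}\|\nabla^sf\|_{\C^0(B_2)},$$
where $C$ depends only on $\phi$ and $j$.
\end{lemma}

\begin{lemma}\label{lem_iso}
For every $\C^1$ immersion $v:M\to\R^4$ there is $\eta>0$ such that each $\C^1$ map $\tilde v$ with:
$$\|\tilde v-v\|_0\le\eta,\qquad |d(\tilde v-v)X|\le\tfrac12|dv\,X|\quad\mbox{for all } X\in TM,$$
is equivalent to $v$.
\end{lemma}
\begin{proof}
The maps $v+t(\tilde v-v)$, $t\in[0,1]$, are immersions. Cover $M$ by finitely many convex coordinate discs, in each of which $\nabla v$ is within $1/10$ of a fixed linear isometry. On each disc all these maps are injective. If $v$ is an embedding, then $|v(x)-v(x')|\ge3\eta$ for some $\eta>0$ and all pairs $x,x'$ not contained in a common disc.
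\end{proof}

\noindent The next statement is the basic stage of \cite{Nash1}.

\begin{lemma}\label{lem_Nash}
Let $u$ be a smooth immersion, strictly short for a metric $g'$. For every $\eta>0$ there is a smooth $v$, equivalent to $u$, with $\|v-u\|_0\le\eta$ and $|\langle dv,dv\rangle-g'|\le\eta$.
\end{lemma}
\begin{proof}
Write $g'-\langle du,du\rangle$ as a finite sum $\sum_i a_i^2dx_i^2$, where $a_i$ is smooth and supported in a disc on which $x_i$ is a coordinate. Splitting the terms into equal parts, we may assume that $a_i^2dx_i^2\le\frac1{16}\langle du,du\rangle$. Starting from $v_0=u$, set:
$$v_i=v_{i-1}+\frac{a_i}{\lambda_i}\big(\cos(\lambda_ix_i)n_1+\sin(\lambda_ix_i)n_2\big),$$
where $n_1,n_2$ is an orthonormal normal frame of $v_{i-1}$ over the disc. This adds $a_i^2dx_i^2+O(1/\lambda_i)$ to the induced metric. Lemma \ref{lem_iso} applies to each step when $\lambda_i$ is large.
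\end{proof}

\noindent We now define the profile of the corrugation.

\begin{lemma}\label{lem_profile}
There are smooth $2\pi$-periodic functions $\Gamma=(\Gamma_1,\Gamma_2):\R\to\R^2$ and $Z:\R\to\R$, of mean zero, and a constant $c>0$, such that:
\begin{itemize}
\item[(i)] $|\Gamma'|^2+2Z'=1$;
\item[(ii)] $|se_1+a\Gamma''(t)|\ge c(s+a)$ for all $s,a\ge0$ and all $t$;
\item[(iii)] $\Gamma_1$ and $Z$ are $\pi$-periodic, while $\Gamma_2(t+\pi)=-\Gamma_2(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\alpha_0\in(0,\pi)$ be the first zero of the Bessel function $J_0$. Then the loop $(\cos(\alpha_0\cos t),\sin(\alpha_0\cos t))$ has mean zero. Let $\Gamma''$ be the positive multiple of this loop for which $|\Gamma'|^2$ has mean $1$, all primitives being taken with mean zero. Then (i) defines $Z$, and (iii) is clear. Property (ii) holds because the angle between $\Gamma''$ and $e_1$ is at most $\alpha_0<\pi$.
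\end{proof}

\noindent Finally, we record the local models.

\begin{lemma}\label{lem_model}
Let $x$ denote normal coordinates at $p\in M$, and let $L:\R^2\to\R^4$ be a linear isometric embedding. Let $B$ be a symmetric bilinear form with values in $(L\R^2)^\perp$, satisfying the Gauss equation $\langle B_{11},B_{22}\rangle-|B_{12}|^2=\kappa(p)$. Then there is a smooth map $u_p$, defined near $p$, with:
$$u_p=Lx+\tfrac12B(x,x)+O(|x|^3),\qquad \langle du_p,du_p\rangle=g+O(|x|^3).$$
\end{lemma}
\begin{proof}
The graph $Lz+\frac12B(z,z)$ has curvature $\kappa(p)$ at $z=0$, and its normal coordinates are $x=z+O(|z|^3)$. Let $u_p$ be this graph, parametrized by $x$. In normal coordinates, the second order Taylor polynomial of a metric is determined by its curvature at the centre.
\end{proof}

\noindent We will use the following forms, after identifying $(L\R^2)^\perp$ with $\R^2$ by an isometry compatible with the orientation of $\R^4$:
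\begin{equation}\label{models}
\begin{split}
& B^0(X,X)=\big(s|X|^2,\;t(X_1^2-X_2^2)\big),\qquad s>0,\quad s^2-t^2=\kappa(p),\\
& B^\pm(X,X)=t\big(X_1^2-X_2^2,\;\pm2X_1X_2\big),\qquad -2t^2=\kappa(p)<0.
\end{split}
\end{equation}
In all three cases $B(X,X)\neq0$ for $X\ne0$. When $X$ goes once around the unit circle, $B^0(X,X)$ has winding number $0$, and $B^\pm(X,X)$ has winding number $\pm2$.

\section{The stage construction}\label{sec_stage}

In this section and the next we work under the assumptions of Theorem \ref{th_pert}. We put:
$$\gamma\doteq\D(u)/\delta,\qquad U_x(s)\doteq y_x^{-1}(B_s).$$
Our first lemma selects finitely many charts $y_\alpha=y_{x_\alpha}$ with weights $w_\alpha=w_{x_\alpha}$. For maps $f$ into $\R^4$ and for symmetric tensors $T$, we then use the norms:
$$\|f\|_j=\max_\alpha\frac{\|f\|_{\C^j(U_\alpha(2))}}{w_\alpha},\qquad
[f]_j=\max_\alpha\frac{\|\nabla^2f\|_{\C^j(U_\alpha(2))}}{w_\alpha},\qquad
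\|T\|_j=\max_\alpha\frac{\|T\|_{\C^j(U_\alpha(2))}}{w^2_\alpha},$$
each computed in the coordinates $y_\alpha$.

\begin{lemma}\label{lem_cells}
There are constants $\bar r,c_1\in(0,1)$ and $J$, depending only on $C_0$, together with finitely many cells $V_\alpha=U_{x_\alpha}(\bar r)$, such that the following holds.
\begin{itemize}
\item[(i)] Each cell meets at most $J$ cells. There are $\zeta_\alpha\in\C_c^\infty(V_\alpha)$ with $\sum_\alpha\zeta_\alpha^2=1$ on $M$, whose $\C^R$ norms are bounded in terms of $C_0$.
\item[(ii)] Each cell carries three phases $\varphi_l$, $l\in I_\alpha$, linear in $y_\alpha$. Every tensor $T$ with $\|T-\gamma\|_0\le3c_1$ decomposes on $V_\alpha$ as:
$$T=\sum_{l\in I_\alpha}c_l(T)\,d\varphi_l^2,\qquad\mbox{with $c_l$ linear and } c_l(T)\ge c_1w_\alpha^2.$$
\item[(iii)] Let $\varphi$ be one of the functions $\varphi_l$, $2\varphi_l$, or $\varphi_l\pm\varphi_{l'}$ with $l\neq l'$, on the intersection of the corresponding cells. For one of these cells, say $V_\alpha$, we have in the chart $y_\alpha$:
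$$c_1\le|d\varphi|\le\frac1{c_1},\qquad |(\nabla v)\xi|\ge c_1w_\alpha|\xi|,\qquad |\II_v(Y,Y)|\ge c_1w_\alpha,$$
for all $\xi\in\R^2$, all unit $Y\in\ker d\varphi$, and every $v$ with $\|\nabla(v-u)\|_{\C^1(V_\alpha)}\le2c_1w_\alpha$.
\end{itemize}
We call such $\varphi$ an admissible phase in the chart $\alpha$.
\end{lemma}
\begin{proof}
{\bf 1. (The cells)} Let $s\le1/C_0$. If $U_x(s)$ meets $U_{x'}(s)$, then $U_{x'}(s)\subset U_x(3C_0s)$, as we see by following straight segments and using (H1). For small $\bar r$, take a maximal family of disjoint sets $U_\alpha(\bar r/(6C_0))$. It is finite by (H1) and compactness, and the sets $U_\alpha(\bar r/2)$ cover $M$. Comparison of areas bounds the number of cells meeting a given one by some $J=J(C_0)$. This yields (i). We may also colour the cells with $J$ colours, so that distinct cells that meet have different colours.

\smallskip

{\bf 2. (The directions)} A nonzero vector-valued quadratic form on $\R^2$ vanishes on at most two lines. Take three unit covectors at mutual angles $\pi/3$ with respect to $\gamma(x_\alpha)$. Their squares form a basis in which $\gamma(x_\alpha)$ has positive coefficients. After a rotation, $\II_u(x_\alpha)$ does not vanish on any of their kernels.

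By (H2) and (H3), the pair $(\gamma/w_\alpha^2,\II_u/w_\alpha)$ lies in a compact set of such data, determined by $C_0$. Hence the covectors $\xi_l$, $l\in I_\alpha$, can be chosen with lower bounds depending only on $C_0$. The same pair is Lipschitz in $y_\alpha$, with a constant depending only on $C_0$. So for small $\bar r$ these bounds persist on $V_\alpha$. They also persist under small changes of $\gamma$, of $\nabla u$ in $\C^1$, and of the directions.

\smallskip

{\bf 3. (The weights)} Assign to the $3J$ pairs (colour, position in the triple) distinct exponents $n\in\{1,\ldots,3J\}$, and set $\varphi_l=\Lambda^{n(l)}\,\xi_l\cdot y_\alpha$. Let $l\neq l'$ belong to cells that meet, with $n(l)>n(l')$. In the chart of $l$, the direction of $d(\varphi_l\pm\varphi_{l'})$ differs from $\xi_l$ by at most $C/\Lambda$. We choose $\Lambda$ large and then $c_1$ small, both in terms of $C_0$.
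\end{proof}

\noindent {\bf Convention on constants.} The constants below depend on $C_0$, on the displayed integer parameters, on the mollifier, and on bounds for finitely many derivatives of the transition maps and of the cutoffs $\zeta_\alpha$. The number of derivatives is determined by the integer parameters. All such bounds are finite, and up to order $R$ they depend only on $C_0$. In a given chart we rescale $\R^4$ so that $w_\alpha=1$. Given $\tau\ge1$, we write:
$$f=\OO(A)\qquad\mbox{if}\qquad |\nabla^jf|\le C_jA\tau^j\quad\mbox{for all } j\ge0.$$
By (H1), this notation does not depend on the choice of chart on an overlap.

\medskip

The next lemma solves the linearized equation on a single mode. Let $v$ be as in Lemma \ref{lem_cells} (iii), and let $\varphi$ be admissible in the chart $\alpha$. For $\mu\ge\tau$ and $\mathbb{C}^4$-valued $f$, define:
$$\mathcal{L}f\doteq 2e^{-i\mu\varphi}\big\langle dv,\,d(e^{i\mu\varphi}f)\big\rangle .$$

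\begin{lemma}\label{lem_lin}
Assume that $\nabla^2v=\OO(1)$ and fix $K\ge1$. There are a unit normal field $N=\OO(1)$ and linear differential operators $\mathcal{P},\mathcal{N}$ such that, for symmetric matrix fields $E=\OO(A)$ and functions $a=\OO(A)$:
\begin{equation*}
\begin{array}{ll}
\mathcal{P}E=\OO(A),& \mathcal{L}\mathcal{P}E=E+\OO\big(A(\tau/\mu)^K\big),\vspace{1mm}\\
\mathcal{N}a=aN+\OO(A\tau/\mu),\qquad& \mathcal{L}\mathcal{N}a=\OO\big(A(\tau/\mu)^K\big).
\end{array}
\end{equation*}
\end{lemma}
\begin{proof}
{\bf 1. (The coefficients)} Write $p=\nabla v$ and $p^+=p(p^Tp)^{-1}$, and let $\Pi$ be the normal projection. As functions of $p$, both $p^+$ and $\Pi$ have bounded derivatives of all orders on the unbounded set $\{p^Tp\ge c_1^2\Id_2\}$. Indeed, each derivative is a polynomial in $p^+$, its transpose, and $\Pi$. Hence $p^+,\Pi=\OO(1)$.

Put $\xi=\nabla\varphi$, let $Y$ be a unit vector in its kernel, and set $b=\II_v(Y,Y)$, so that $|b|\ge c_1$. Let $N$ be the unit normal orthogonal to $b$ that completes $\partial_1v,\partial_2v,b$ to a positive basis. With $z_j=\langle f,\partial_jv\rangle$ we have:
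\begin{equation}\label{Lf}
(\mathcal{L}f)_{jk}=i\mu(\xi_jz_k+\xi_kz_j)+\partial_jz_k+\partial_kz_j-2\langle f,\partial^2_{jk}v\rangle.
\end{equation}

\smallskip

{\bf 2. (A first approximate inverse)} Given $E$, define $f^0=-\frac12E(Y,Y)\,b/|b|^2$. The matrix $E+2\langle f^0,\nabla^2v\rangle$ vanishes on $(Y,Y)$. It therefore equals $\xi\otimes\beta+\beta\otimes\xi$ for a unique $\beta=\OO(A)$. Set:
$$\mathcal{P}_0E=f^0+\frac{p^+\beta}{i\mu}.$$
For this field $z=\beta/(i\mu)$, so (\ref{Lf}) gives:
$$\mathcal{L}\mathcal{P}_0E=E+\mathcal{R}E,\qquad
(\mathcal{R}E)_{jk}=\frac{1}{i\mu}\big(\partial_j\beta_k+\partial_k\beta_j-2\langle p^+\beta,\partial^2_{jk}v\rangle\big)=\OO(A\tau/\mu).$$

\smallskip

{\bf 3. (Iteration)} Define $\mathcal{P}=\mathcal{P}_0\sum_{j<K}(-\mathcal{R})^j$. Then $\mathcal{L}\mathcal{P}E=E-(-\mathcal{R})^KE$. Next, the matrix $E_a=\mathcal{L}(aN)=-2a\langle N,\nabla^2v\rangle=\OO(A)$ vanishes on $(Y,Y)$. The corresponding $f^0$ is zero, and so $\mathcal{P}E_a=\OO(A\tau/\mu)$. We set $\mathcal{N}a=aN-\mathcal{P}E_a$.
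\end{proof}

\noindent We are ready for the stage. Given a smooth map $v$ and a smooth symmetric tensor $T^0$, we mollify them in each chart and put:
$$v_\alpha=S_\tau v,\qquad T=\sum_\alpha\zeta_\alpha^2\,S_\tau T^0,\qquad
\sigma=\max_\alpha\frac{\|\nabla(v-v_\alpha)\|_{\C^1(V_\alpha)}}{w_\alpha}.$$

\begin{proposition}\label{prop_stage}
Fix $K\ge1$ and assume that:
\begin{equation}\label{ass_stage}
\max\big\{\|v-u\|_2,\;\|T^0-\gamma\|_0,\;\|T-T^0\|_0,\;\sigma\big\}\le c_1.
\end{equation}
If $\mu/\tau\ge C$ and $0<\delta'\le\mu^{-2}$, then there exists $\psi\in\C^\infty(M,\R^4)$ such that the metric increment $\Delta=2\langle dv,d\psi\rangle+\langle d\psi,d\psi\rangle$ and the field $\psi$ satisfy, for all $j\ge0$:
\begin{align}
&\|\psi\|_j\le C_j\,\delta'^{1/2}\mu^{j-1},\label{st1}\\
&\|\Delta-\delta'T\|_0\le C\,\delta'^{1/2}\big((\tau/\mu)^K+\sigma+\delta'\mu\big),\label{st2}\\
&\|\Delta\|_j\le C_j\,\delta'^{1/2}\sum_{i\le j}(1+[v]_i)\,\mu^{j-i}.\label{st3}
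\end{align}
The constants do not depend on $v,T^0,\tau,\mu,\delta'$.
\end{proposition}
\begin{proof}
{\bf 1. (The principal perturbation)} By Lemma \ref{lem_moll} and (\ref{ass_stage}), we have $\nabla^2v_\alpha=\OO(1)$ and $T=\OO(1)$. Thus Lemma \ref{lem_lin} applies to $v_\alpha$ and to every phase admissible in the chart $\alpha$. For real amplitudes $a_l=\OO(1)$, $l\in I_\alpha$, compactly supported in $V_\alpha$, set:
$$\psi'=\frac{\sqrt2}{\mu}\sum_l\Re\big(e^{i\mu\varphi_l}\mathcal{N}_la_l\big).$$
Then:
$$d\psi'=\sqrt2\sum_l\Re\big(e^{i\mu\varphi_l}\Xi_l\big),\qquad \Xi_l=i\,a_lN_l\,d\varphi_l+\OO(\tau/\mu),$$
where $\Xi_l$ is linear in $a_l$. Multiplying out, we obtain:
\begin{equation}\label{quad}
\langle d\psi',d\psi'\rangle=\sum_l\big(a_l^2\,d\varphi_l^2+\mathcal{Q}_l(a_l,a_l)\big)+\sum_\varphi\Re\big(e^{i\mu\varphi}E_\varphi\big).
\end{equation}
The last sum runs over the admissible phases $2\varphi_l$ and $\varphi_l\pm\varphi_{l'}$. The tensors $E_\varphi=\OO(1)$ are compactly supported in the corresponding intersections of cells. Each $\mathcal{Q}_l$ is a bilinear differential operator, which maps arguments of sizes $\OO(A)$ and $\OO(A')$ to $\OO(AA'\tau/\mu)$.

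\smallskip

{\bf 2. (The K\"all\'en iteration)} For a tensor $T'=\OO(1)$ with $\|T'-\gamma\|_0\le3c_1$, define:
$$a_l(T')=\zeta_\alpha\,c_l(T')^{1/2},\qquad \mathcal{Q}(T')=\sum_l\mathcal{Q}_l\big(a_l(T'),a_l(T')\big).$$
Then $\sum_la_l(T')^2d\varphi_l^2=T'$ and $\mathcal{Q}(T')=\OO(\tau/\mu)$. Moreover, since the $c_l$ are bounded away from zero, $T'-T''=\OO(A)$ implies $\mathcal{Q}(T')-\mathcal{Q}(T'')=\OO(A\tau/\mu)$.

Put $T_0=T$ and $T_{i+1}=T-\mathcal{Q}(T_i)$ for $i\le K$. These tensors stay within $3c_1$ of $\gamma$ when $\mu/\tau$ is large, and by induction $T_{i+1}-T_i=\OO((\tau/\mu)^{i+1})$. We choose $a_l=a_l(T_K)$. The first sum in (\ref{quad}) then equals:
$$T_K+\mathcal{Q}(T_K)=T+T_K-T_{K+1}=T+\OO\big((\tau/\mu)^K\big).$$

\smallskip

{\bf 3. (The corrector and the bounds)} Define:
$$\psi''=-\sum_\varphi\Re\big(e^{i\mu\varphi}\mathcal{P}_\varphi E_\varphi\big),\qquad \psi=\delta'^{1/2}\psi'+\delta'\psi''.$$
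We have $\|\psi'\|_j\le C_j\mu^{j-1}$ and $\|\psi''\|_j\le C_j\mu^j$, which gives (\ref{st1}).

For each summand $f$ of $\psi$, constructed in the chart $\alpha$, we split:
$$2\langle dv,df\rangle=2\langle dv_\alpha,df\rangle+2\langle d(v-v_\alpha),df\rangle.$$
By Lemma \ref{lem_lin}, the first terms add up to $-\delta'\sum_\varphi\Re(e^{i\mu\varphi}E_\varphi)$, with an error whose norm $\|\cdot\|_j$ is at most $C_j\delta'^{1/2}(\tau/\mu)^K\mu^j$. They thus cancel the oscillatory part of $\delta'\langle d\psi',d\psi'\rangle$. The second terms are bounded by $C\sigma\delta'^{1/2}$. The terms of $\langle d\psi,d\psi\rangle$ that contain $\psi''$ are bounded by $C\delta'^{3/2}\mu$. This proves (\ref{st2}). The same splitting yields (\ref{st3}), because $\|\nabla(v-v_\alpha)\|_{\C^i(V_\alpha)}\le C_iw_\alpha[v]_i$ by Lemma \ref{lem_moll}.
\end{proof}

\section{The iteration scheme and a proof of Theorem \ref{th_pert}}\label{sec_iter}

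{\bf 1. (The parameters)} Let $k_n$ be integers, to be chosen in step 4, with $k_0=24$ and $k_{n+1}-k_n\in\{0,1\}$. Define:
$$\delta_0=\delta,\qquad \delta_{n+1}=\delta_n^{5/4},\qquad \mu_n=\delta_n^{-1/k_n},\qquad \tau_n=\mu_n^{9/10},\qquad \mu_{-1}=1.$$
Since $k_n/k_{n-1}\le25/24$, we have $\mu_{n-1}\le\mu_n^{5/6}$. At the $n$-th stage we take $K=10k_n$, and a mollifier with $q=30k_n$ that depends only on $k_n$. Then:
\begin{equation}\label{ratios}
(\tau_n/\mu_n)^K=\delta_n,\qquad (\mu_{n-1}/\tau_n)^q\le\delta_n^2,\qquad \mu_n\le\delta_n^{-1/24}.
\end{equation}
We will construct $v_0=u$ and $v_{n+1}=v_n+\psi_n$, such that $\D_n=\D(v_n)$ satisfies:
\begin{equation}\label{induc}
\|\D_n-\delta_n\gamma\|_0\le\frac{c_1}2\delta_n,\qquad \|v_n-u\|_2\le\sum_{i<n}\delta_i^{1/3}.
\end{equation}
Both bounds are trivial for $n=0$. The field $\psi_n$ will be given by Proposition \ref{prop_stage}, applied with:
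$$v=v_n,\qquad T^0=\frac{\D_n-\delta_{n+1}\gamma}{\delta_n},\qquad \delta'=\delta_n,\qquad \tau=\tau_n,\qquad \mu=\mu_n.$$
Below, $C(k,j)$ and $C(k)$ are constants nondecreasing in $k$. They obey the convention of section \ref{sec_stage}, except that they may also depend on finitely many derivatives of $u$ and $\gamma$.

\smallskip

{\bf 2. (Higher derivatives)} Assume that $\psi_i$ has been constructed for $i<n$. By (\ref{st1}) and (\ref{ratios}):
$$[v_n]_j\le[u]_j+\sum_{i<n}C(k_i,j)\,\delta_i^{1/3}\mu_i^j\le C(k_n,j)\,\mu_{n-1}^j.$$
The same bound holds at all earlier indices. Inserting it in (\ref{st3}) and summing gives:
$$\|\D_n\|_j\le\|\D_0\|_j+\sum_{i<n}C(k_i,j)\,\delta_i^{1/2}\mu_i^j\le C(k_n,j)\,\mu_{n-1}^j.$$
The constants do not accumulate with $n$, because those in (\ref{st1}) do not depend on $v$. Lemma \ref{lem_moll} and (\ref{ratios}) now imply:
\begin{equation}\label{mollerr}
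\sigma\le C(k_n)\,\delta_n^2,\qquad \delta_n\|T-T^0\|_0\le C(k_n)\,\delta_n^2.
\end{equation}

\smallskip

{\bf 3. (The induction step)} By (\ref{induc}) and (\ref{mollerr}), the assumptions of Proposition \ref{prop_stage} hold if $\delta$ is small in terms of $C_0$ and $\delta_n$ is small in terms of $k_n$. The new defect satisfies:
$$\D_{n+1}-\delta_{n+1}\gamma=\delta_n(T^0-T)-(\Delta-\delta_nT).$$
From (\ref{st2}), (\ref{ratios}) and (\ref{mollerr}) we get:
$$\|\D_{n+1}-\delta_{n+1}\gamma\|_0\le C(k_n)\,\delta_n^{35/24}\le\frac{c_1}{2}\delta_{n+1},$$
again for $\delta_n$ small in terms of $k_n$. We also require that the constants in (\ref{st1}) be at most $\delta_n^{-1/8}$ for all $j\le k_n$. Then:
\begin{equation}\label{psin}
\|\psi_n\|_j\le\delta_n^{3/8-(j-1)/k_n}\qquad\mbox{for }\; j\le k_n.
\end{equation}
In particular $\|\psi_n\|_2\le\delta_n^{1/3}$, which proves (\ref{induc}) at $n+1$.

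\smallskip

{\bf 4. (Convergence)} All the smallness requirements are met when $\delta_n\le\delta_*(k_n)$, for certain positive numbers $\delta_*(k)$. The number $\delta_*(24)$ involves only a universal number of derivatives of the data. We let $R$ be this number, so that $\delta_*(24)$ depends only on $C_0$, and we take $\bar\delta\le\delta_*(24)$.

Put $k_{n+1}=k_n+1$ if $\delta_{n+1}\le\delta_*(k_n+1)$, and $k_{n+1}=k_n$ otherwise. Then the construction never stops, and $k_n\to\infty$. By (\ref{psin}), for each $j$ we have $\|\psi_n\|_j\le\delta_n^{1/4}$ for all large $n$. Hence $v_n$ converges in $\C^\infty$ to a map $\tilde u$. By (\ref{induc}), it satisfies $\D(\tilde u)=0$ and $\|\tilde u-u\|_2\le2\delta^{1/3}$. In view of (H1), this gives (\ref{close}) after decreasing $\bar\delta$. \qed

\section{The preparation near the critical points}\label{sec_crit}

From now on, $u$ is as in Theorem \ref{th_final}. By Lemma \ref{lem_iso} we may assume that it is smooth. Fix a Morse function $\varphi$ on $M$ with the critical set $P$. If $e(u)\neq0$, we use (\ref{hyp}) to arrange that $\varphi$ has at least $|e(u)|/2$ local maxima in the set $\{\kappa<0\}$. To exactly $|e(u)|/2$ of these we attach a form $B_p=B^\pm$ from (\ref{models}), with the sign of $e(u)$. To every other $p\in P$ we attach a form $B_p=B^0$.

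Let $r$ be the distance to $P$. For a small parameter $\varrho>0$, put $\Omega_s=\{r\le s\varrho\}$. Near $P$, let $\theta_1=d\varphi/|d\varphi|$, and let $\theta_2$ be a unit form orthogonal to $\theta_1$. Fix smooth functions $\chi_1,\chi_2$ of $r/\varrho$, with values in $[0,1]$, such that:
\begin{equation*}
\begin{array}{lll}
\chi_1=0 \mbox{ on }\Omega_2,\quad&\chi_1>0\mbox{ off }\Omega_2,\quad&\chi_1=1\mbox{ off }\Omega_3,\\
\chi_2=0 \mbox{ on }\Omega_1,&\chi_2=1\mbox{ off }\Omega_{3/2}.&
\end{array}
\end{equation*}

\begin{proposition}\label{prop_prep}
There is $C_1$, depending only on $g$, $\varphi$ and the forms $B_p$, such that the following holds. For all small $\epsilon,\eta>0$, and then for all sufficiently small $\varrho$, there is a smooth immersion $u_0$, equivalent to $u$, with $\|u_0-u\|_0\le\eta$, whose defect $D=\D(u_0)$ and second fundamental form $\II$ satisfy:
\begin{itemize}
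\item[(i)] $D=\varrho^{5/2}(\chi_1^2\theta_1^2+\chi_2^2\theta_2^2)$ on $\Omega_4$;
\item[(ii)] $D\le10\epsilon^2g$ on $M$; off $\Omega_3$, $D$ is positive definite and the ratio of its eigenvalues is at most $20$;
\item[(iii)] on $\Omega_4$, the covariant Hessian with respect to $g$ obeys $|\nabla^2u_0|\le C_1$, and $|\II(X,X)|\ge|X|^2/C_1$ for all $X$;
\item[(iv)] the indices of the normal field $\II(\nabla\varphi,\nabla\varphi)$ at the points of $P$ add up to $e(u_0)$.
\end{itemize}
\end{proposition}
\begin{proof}
{\bf 1. (Inserting the models)} Lemma \ref{lem_Nash} gives $v$, equivalent and uniformly close to $u$, whose induced metric is within $\epsilon^4$ of $(1-\epsilon^2)^2g$. At $p\in P$, the differential $dv(p)$ is within $O(\epsilon^4)$ of $(1-\epsilon^2)L$, for a linear isometric embedding $L$. Let $u_p$ be given by Lemma \ref{lem_model} for $L$ and $B_p$.

Using a cutoff at a small scale $r_1$, we change $v$ so that it equals $v(p)+(1-\epsilon^2)u_p$ on $\{r\le r_1\}$. The change is $O(\epsilon^4)$ in $\C^1$ and $O(r_1)$ in $\C^0$. The defect of the resulting map is $(2\epsilon^2+O(\epsilon^4))g$.

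\smallskip

{\bf 2. (Letting the defect degenerate at $P$)} Choose a function $F$, smooth on $(0,\infty)$, with:
\begin{equation*}
\begin{split}
&F(s)=s^{5/2}\mbox{ near }0,\qquad F(s)=\epsilon^2\mbox{ for } s\ge r_1/2,\\
&F(s)\ge s^{5/2}\mbox{ on }(0,r_1],\qquad 0\le sF'\le3F.
\end{split}
\end{equation*}
For $\varrho\ge0$ put $f=F(\sqrt{r^2+\varrho^2})$. Define $v_\varrho=v(p)+(1-f)u_p$ on $\{r\le r_1\}$, and keep the map of step 1 elsewhere. Since $\langle u_p,du_p\rangle=r\,dr+O(r^2)$, on $\{r\le r_1\}$ we have:
$$\D(v_\varrho)=(2f-f^2)g+\big(2(1-f)rf'-(rf')^2\big)dr^2+O(r^3+rf).$$
Here $0\le rf'\le3f$ and $r^3\le r^{1/2}f$. So for small $r_1$ we get $fg\le\D(v_\varrho)\le9fg$ on all of $M$.

As $\varrho\to0$, the maps $v_\varrho$ converge in $\C^2$ to $v_0$, and $\nabla^2v_0(p)=B_p\neq0$. The condition $\II=0$ has codimension six among the $2$-jets of immersions. By transversality, we may add to all $v_\varrho$ the same $\C^\infty$-small perturbation, supported away from $P$, so that $\II_{v_0}\neq0$ everywhere. For small $\varrho>0$ we then have:
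\begin{equation}\label{vrho}
\tfrac12fg\le\D(v_\varrho)\le10fg,\qquad |\II_{v_\varrho}|\ge c,\qquad |\nabla^jv_\varrho|\le C\varrho^{2-j}\quad\mbox{for }2\le j\le R+1,
\end{equation}
where $c,C>0$ do not depend on $\varrho$. Moreover, $|\nabla^j\D(v_\varrho)|\le C\varrho^{5/2-j}$ on $\Omega_5$ for $j\le R$.

\smallskip

{\bf 3. (Prescribing the defect)} Define $D$ by (i) on $\Omega_4$, and by $D=\D(v_\varrho)$ off $\Omega_5$. In between, interpolate convexly between $\varrho^{5/2}g$ and $\D(v_\varrho)$, with a cutoff in $r/\varrho$. Then (ii) holds, and on $M$:
\begin{equation}\label{Ddiff}
|\nabla^j(D-\D(v_\varrho))|\le C\varrho^{5/2-j}\qquad\mbox{for } j\le R.
\end{equation}
We apply Theorem \ref{th_pert} to the metric $g-D$ and the map $(1-\delta\varrho^2)^{1/2}v_\varrho$. The charts are the normal coordinates of $g$ divided by $\varrho$, and all weights equal $\varrho^2$. By (\ref{vrho}), conditions (H1) and (H2) hold with $C_0$ independent of $\varrho$ and $\delta$. The defect in question is:
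$$\delta\varrho^2\langle dv_\varrho,dv_\varrho\rangle+\D(v_\varrho)-D.$$
In our charts, the first term is positive definite and of order $\delta\varrho^4$. The rest is $O(\varrho^{9/2})$ in $\C^R$, by (\ref{Ddiff}). So (H3) holds for any fixed small $\delta$, once $\varrho$ is small.

We obtain a smooth $u_0$ with defect exactly $D$. By (\ref{close}), its $\C^2$ distance from $v_\varrho$ is at most $C\delta^{1/4}+o(1)$ as $\varrho\to0$.

\smallskip

{\bf 4. (Conclusion)} For small $\delta$ and $\varrho$, the Hessian of $u_0$ on $\Omega_4$ is as close to $B_p$ as we wish. This gives (iii). The gradient $\nabla\varphi$ has index $1$ at a local maximum. So $\II(\nabla\varphi,\nabla\varphi)$ has index $\pm2$ at the points of type $B^\pm$ and index $0$ at the others. The sum of these indices is $e(u)$.

Finally, $u_0$ differs from the map given by Lemma \ref{lem_Nash} by $O(\epsilon^2)$ in $\C^1$, and by an arbitrarily small amount in $\C^0$. By Lemma \ref{lem_iso} it is equivalent to $u$. In particular $e(u_0)=e(u)$, and (iv) follows.
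\end{proof}

\section{The corrugation and a proof of Theorem \ref{th_final}}\label{sec_final}

The parameters are chosen in the following order. First comes a small $\delta$, depending only on $g$, $\varphi$ and $C_1$. Then we take $\epsilon\le\delta$ and $\varrho$ with $\varrho^{1/4}\le\delta$, small enough for Proposition \ref{prop_prep}, and fix the map $u_0$. Finally, we let $\lambda\to\infty$.

The constants $C$, and those in $O(\cdot)$, depend only on $g,\varphi,C_1$. The symbols $O_*(\cdot)$ and $o(\cdot)$ refer to $\lambda\to\infty$ with everything else fixed. All estimates are uniform in $x\in M$.

\medskip

\noindent{\bf Proof of Theorem \ref{th_final}.}

{\bf 1. (The tangent frame)} On $M\setminus P$, let $X_2$ be a unit vector tangent to the level curves of $\varphi$; its sign will be irrelevant. Let $X_1$ be the unit vector with $X_1\varphi>0$ that is parallel to $\nabla\varphi$ on $\Omega_4$, and is $D$-orthogonal to $X_2$ off $\Omega_3$. The two definitions agree on the overlap. By Proposition \ref{prop_prep} (ii), the angle between $X_1$ and $X_2$ is bounded away from $0$ and $\pi$. We have:
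$$D(X_1,X_2)=0,\qquad D(X_1,X_1)=a^2,\qquad D(X_2,X_2)=b^2,$$
where $a,b\ge0$ are smooth on $M$, and $a\le Cb\le C\epsilon$. The function $a$ is positive exactly off $\Omega_2$. The function $b$ vanishes on $\Omega_1$, and it is bounded below on a neighbourhood of $\mathrm{supp}\,a$. Define the phase and its frequency by:
$$\Phi=\frac{\lambda\varphi}{\varrho},\qquad \nu=X_1\Phi>0.$$
Since the critical points are nondegenerate, on $\Omega_4\setminus\Omega_{1/2}$ we have:
\begin{equation}\label{annulus}
\lambda/C\le\nu\le C\lambda,\qquad |\nabla X_i|\le C/\varrho,\qquad b\le\varrho^{5/4}.
\end{equation}

\smallskip

{\bf 2. (The normal frame)} By Proposition \ref{prop_prep} (iii) and (iv), and because $M$ is connected, the field $\II(X_1,X_1)/|\II(X_1,X_1)|$ extends from $\Omega_4\setminus P$ to a smooth unit normal field $n$ on $M\setminus P$. This is where the Euler number is used.

Its orthogonal complement in the normal bundle is a real line bundle, which is nontrivial if $M$ is nonorientable. The complexification of that bundle is trivial, as $M\setminus P$ is homotopy equivalent to a graph. Fix a unit section of the complexification, and write it locally as $e^{i\vartheta}n^\perp$, with $n^\perp$ real. The only ambiguity is $(\vartheta,n^\perp)\sim(\vartheta+\pi,-n^\perp)$. So by Lemma \ref{lem_profile} (iii), the following are well defined and smooth on $(M\setminus P)\times\R$:
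$$G(x,t)=\Gamma_1(t+\vartheta)\,n+\Gamma_2(t+\vartheta)\,n^\perp,\qquad H(x,t)=Z(t+\vartheta).$$
Let $\hat G$ be the primitive of $G$ in $t$ that has mean zero. Let $T$ be the tangent vector of $u_0$ with $\langle T,X_1u_0\rangle=1$ and $\langle T,X_2u_0\rangle=0$. Note that $|T|\le C$.

\smallskip

{\bf 3. (The corrugation)} Put $\bar a=(1-\delta)^{1/2}a$. Evaluating the profiles at $t=\Phi(x)$, we define:
\begin{equation}\label{corr}
\begin{split}
&U=u_0+\frac{\bar a}{\nu}\,G+\Big(\frac{\bar a^2}{\nu}\,H+\frac{\bar a}{\nu^2}\,\big\langle\hat G,\II(X_1,X_1)\big\rangle\Big)T,\\
&\bar U=(1-\delta\lambda^{-2})^{1/2}\,U.
\end{split}
\end{equation}
These maps are smooth on $M$, and $U=u_0$ on $\Omega_2$. We will show that $\bar U$ satisfies the hypotheses of Theorem \ref{th_pert}, with $C_0$ depending only on $g,\varphi,C_1$.

\smallskip

{\bf 4. (The charts)} Fix $x\in M$. With all the functions evaluated at $x$, define:
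$$m_1=(a^2+\lambda^{-2})^{1/2},\quad m_2=(b^2+\delta\lambda^{-2})^{1/2},\quad
\ell_1=\frac1\nu,\quad w=\ell_1m_1,\quad \ell_2=\frac{\delta^{1/2}w}{m_2}.$$
The chart at $x$ is the inverse of:
$$B_4\ni y\mapsto\exp_x\big(\ell_1y_1X_1(x)+\ell_2y_2X_2(x)\big),$$
and its weight is $w_x=w$. For $x\in\Omega_1$ we replace $\nu$ by $\lambda$, and $X_1(x),X_2(x)$ by any orthonormal basis; there $\ell_1=\ell_2=1/\lambda$. Since $a\le Cb$, and since $m_1\le1$ and $m_2\le\delta^{1/2}$ for large $\lambda$, we have:
\begin{equation}\label{ells}
w\le\ell_1,\qquad w\le\ell_2\le C\ell_1,\qquad \ell_1=O_*(\lambda^{-1}),\qquad \lambda^{-2}=O_*(w).
\end{equation}
In the rest of the proof, {\em all estimates are in the norm of $\C^{R+1}(B_4)$ in this chart}.

A fixed smooth function differs from its value at $x$ by $O_*(1/\lambda)$. Being smooth and nonnegative, $a$ and $b$ satisfy $|\nabla a|\le C_*a^{1/2}$ and $|\nabla b|\le C_*b^{1/2}$, with $C_*$ independent of $\lambda$. Since $s^{1/2}/\lambda\le\lambda^{-1/2}(s+1/\lambda)$ for $s\ge0$, it follows that:
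\begin{equation}\label{slow}
a-a(x)=o(m_1),\qquad \lambda^{-1}\nabla a=o(m_1),\qquad b-b(x)=o(m_2).
\end{equation}
For $x\notin\Omega_1$ we also have $\Phi=\Phi(x)+y_1+o(1)$, and we claim that:
\begin{equation}\label{frames}
(\partial_{y_1},\partial_{y_2})=(\ell_1X_1,\ell_2X_2)(\Id_2+E),\qquad E=O(\delta^{1/2})+o(1).
\end{equation}
Indeed, the components of $\ell_i^{-1}\partial_{y_i}-X_i$ in the frame $X_1,X_2$ are at most $C\ell_1\max_j|\nabla X_j(x)|+O_*(\lambda^{-2})$. So all entries of $E$ are $o(1)$, except possibly the one in which this bound is multiplied by $\ell_1/\ell_2=m_2/(\delta^{1/2}m_1)$. If $x\notin\Omega_4$, then $m_1$ is bounded below, and that entry is $o(1)$ as well. If $x\in\Omega_4$, then $\ell_1\le Cm_1$, and by (\ref{annulus}) it is at most $C\varrho^{1/4}\delta^{-1/2}+o(1)\le C\delta^{1/2}+o(1)$.

We now check (H1). For overlapping charts, the values of $m_1$, $m_2$, $\ell_1$, $\ell_2$ and $w$ are comparable, by (\ref{annulus}) and (\ref{slow}). If both centres lie outside $\Omega_1$, then (\ref{frames}) bounds the Jacobian matrix of the transition map and, inductively, its derivatives. If one centre lies in $\Omega_1$, then all four lengths are comparable to $1/\lambda$. Both charts are then normal coordinates at the scale $1/\lambda$, up to bounded linear maps.

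\smallskip

{\bf 5. (Verification of (H2))} By (\ref{ells}) and (\ref{slow}), freezing the slow variables at $x$ gives:
$$U-u_0=\ell_1\bar a(x)\,G\big(x,\Phi(x)+y_1\big)+\ell_1\bar a(x)^2H\big(x,\Phi(x)+y_1\big)T(x)+o(w),$$
where the two explicit terms are absent if $a(x)=0$. Also:
$$\partial^2_{y_iy_j}u_0=\ell_i\ell_j\,\nabla^2u_0(x)(X_i,X_j)+o(w).$$
The last expression is $O(w)$ for $x\in\Omega_4$, by Proposition \ref{prop_prep} (iii) and since $\ell_1\le Cm_1$. It is $o(w)$ for $x\notin\Omega_4$. Hence the derivatives of $U$ of orders $2,\ldots,R$ are $O(w)$.

Next, $|X_i(U-u_0)|\le C\epsilon+o(1)$. Together with (\ref{ells}), this gives $|(\nabla U)\xi|\ge w|\xi|/C$. It also shows that the tangent planes of $U$ and $u_0$ differ by $O(\epsilon)+o(1)$. Therefore, pointwise on $B_4$:
$$\II_U(\partial_{y_1},\partial_{y_1})=\ell_1\big(\ell_1\II(X_1,X_1)(x)+\bar a(x)\,\partial_t^2G\big)+O(\epsilon w)+o(w).$$
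For $x\in\Omega_4\setminus\Omega_1$, the vector $\II(X_1,X_1)$ equals $sn$ with $s\ge1/C_1$. By Lemma \ref{lem_profile} (ii), the parenthesis has length at least $m_1/C$. The same holds for $x\in\Omega_1$, where $a=0$. It also holds for $x\notin\Omega_4$, where $a$ is bounded below and the first term is $o(1)$. Thus $|\II_U|\ge w/C$. The same bounds follow for $\bar U$.

\smallskip

{\bf 6. (The induced metric)} Let $x\notin\Omega_1$. Since $X_1\Phi=\nu$ and $X_2\Phi=0$, we may write:
$$X_1U=X_1u_0+\bar a\,\partial_tG+\bar a^2\partial_tH\,T+\rho_1,\qquad X_2U=X_2u_0+\rho_2.$$
Let $X_iG$ denote the derivative in the variable $x$ only. By (\ref{corr}) and (\ref{slow}):
$$\rho_1=X_1\Big(\frac{\bar a}{\nu}\Big)G+\frac{\bar a}{\nu}\Big(X_1G+\big\langle G,\II(X_1,X_1)\big\rangle T\Big)+\rho_1',\qquad
\rho_2=X_2\Big(\frac{\bar a}{\nu}\Big)G+\frac{\bar a}{\nu}X_2G+\rho_2'.$$
The remainders $\rho_i'$ come from differentiating the slow coefficients of the tangential terms in (\ref{corr}). They are both $o(m_1^2)$ and $O_*(m_1/\lambda)$. The field $G$ is normal, so that $\langle X_iG,X_ju_0\rangle=-\langle G,\II(X_i,X_j)\rangle$. Consequently:
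\begin{equation*}
\begin{split}
&\rho_i=o(m_1),\qquad \rho_i=O_*(1/\lambda),\qquad \langle\rho_i,X_ju_0\rangle=O_*(m_1/\lambda),\\
&\langle\rho_1,X_1u_0\rangle=o(m_1^2).
\end{split}
\end{equation*}
In the last estimate, the two terms containing $\II(X_1,X_1)$ cancel; this is the purpose of the term with $\hat G$ in (\ref{corr}). Using Lemma \ref{lem_profile} (i), we find that $\Delta=\langle dU,dU\rangle-\langle du_0,du_0\rangle$ satisfies:
\begin{equation}\label{Delta}
\begin{split}
&\Delta(X_1,X_1)=(1-\delta)a^2+O(\epsilon^2m_1^2)+o(m_1^2),\\
&\Delta(X_1,X_2)=o(m_1m_2),\qquad \Delta(X_2,X_2)=o(m_2^2).
\end{split}
\end{equation}
To see the second line, note that both entries are $O_*(m_1/\lambda)$. They vanish unless the chart meets $\mathrm{supp}\,a$, and in that case $m_2$ is bounded below independently of $\lambda$.

\smallskip

{\bf 7. (Verification of (H3))} We have:
$$\D(\bar U)=D-\Delta+\delta\lambda^{-2}\langle dU,dU\rangle.$$
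In the frame $X_1,X_2$, the tensor $\langle dU,dU\rangle$ equals $g+O(\epsilon^2)+o(1)$. Moreover, $g(X_1,X_2)=0$ on $\Omega_4$, while $\lambda^{-2}=o(m_1m_2)$ off $\Omega_3$. By (\ref{slow}), (\ref{Delta}) and $\epsilon\le\delta$, we get:
\begin{equation*}
\begin{split}
&\D(\bar U)(X_1,X_1)=\delta m_1^2\big(1+O(\delta)+o(1)\big),\\
&\D(\bar U)(X_2,X_2)=m_2^2\big(1+O(\delta)+o(1)\big),\\
&\D(\bar U)(X_1,X_2)=\delta^{1/2}m_1m_2\big(O(\delta)+o(1)\big).
\end{split}
\end{equation*}
The lengths were chosen so that $\delta^{1/2}\ell_1m_1=\ell_2m_2=\delta^{1/2}w$. By (\ref{frames}), in the coordinates $y$ we obtain:
$$\D(\bar U)=\delta w^2\big(\Id_2+O(\delta^{1/2})+o(1)\big).$$
The same is true for $x\in\Omega_1$. Indeed, in such a chart $U=u_0$, and $D=o(\lambda^{-2})$ by (\ref{slow}). This proves (H3).

\smallskip

{\bf 8. (Conclusion)} We have verified (H1)--(H3) with $C_0$ depending only on $g,\varphi,C_1$. So we may take $\delta\le\bar\delta(C_0)$ from the outset. For large $\lambda$, Theorem \ref{th_pert} yields a smooth solution $\tilde u$ of (\ref{II}). By (\ref{close}) and (\ref{ells}), at each $x$:
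$$|\tilde u-\bar U|\le w_x=o(1),\qquad |X_i(\tilde u-\bar U)|\le\frac{\delta^{1/4}w_x}{\ell_i}\le\delta^{1/4}.$$
Hence $\|\tilde u-u_0\|_0=o(1)$ and $|d(\tilde u-u_0)|\le C\delta^{1/4}+o(1)$. By Lemma \ref{lem_iso}, $\tilde u$ is equivalent to $u_0$, and hence to $u$, when $\lambda$ is large. Since $u_0$ is arbitrarily close to $u$, the first assertion follows.

For the converse, let $\tilde u$ be a $\C^2$ solution. In an orthonormal frame, the Gauss equation gives:
$$\kappa=\langle\II_{11},\II_{22}\rangle-|\II_{12}|^2\le\tfrac14|\II_{11}+\II_{22}|^2.$$
If $\kappa>0$, then the mean curvature vector is a normal field without zeros, and so $e(\tilde u)=0$. \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{cor_emb}.}
Every closed surface embeds in $\R^4$. After scaling, the embedding is strictly short and lies inside the given ball. It remains to check (\ref{hyp}).

For orientable $M$ we have $e(u)=0$. If $\chi(M)<0$, then $\min\kappa<0$ by the Gauss-Bonnet theorem. The standard embedding of the Klein bottle projects to an immersion in $\R^3$. The fourth coordinate vector is then nowhere tangent, so $e(u)=0$. For the projective plane, $\min\kappa<0$ is assumed.

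Finally, Whitney's congruence $e(u)\equiv2\chi(M)\pmod 4$ for embeddings \cite{W1,Massey} shows that $e(u)\ne0$ for every embedded projective plane. By the last part of Theorem \ref{th_final}, no such $\C^2$ embedding is isometric when $\kappa>0$. \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{cor_map}.}
We may assume that the map $u$ is smooth and that $M$ is connected. In a small normal coordinate disc, precompose $u$ with $x\mapsto\chi(|x|)x$. Here $\chi$ increases from $0$ near the centre to $1$ near the boundary, so slowly that $|x|\chi'(|x|)$ is small. The new map is uniformly close to $u$, strictly short, and constant on a smaller disc.

A generic $\C^1$-small perturbation of it is an immersion, whose differential is as small as we please on that disc. Whitney's local modification \cite{W2} adds one double point of either sign, and it changes the normal Euler number by $\pm2$. It multiplies the size of the differential by at most a fixed factor. Performing it finitely many times, in disjoint tiny subdiscs, we obtain a strictly short immersion close to $u$ with normal Euler number zero. Theorem \ref{th_final} applies to this immersion. \qed

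\end{document}
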